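# Polynomial Siegel disks are Jordan domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Siegel disk of every complex polynomial is a Jordan domain. Its boundary contains a critical point of the return map if and only if the rotation number is a Herman number. There is no restriction on the degree or the rotation number. The main external input is the uniform a priori bounds of Dudko–Lyubich and Dudko–Luo–Zhang, which concern only bounded type Siegel disks with all critical points on the boundary.

## 1. Introduction

In the 1980s Douady and Sullivan asked whether the boundary of a Siegel disk is always a Jordan curve. A companion conjecture says that the boundary contains a critical point exactly when the rotation number $\theta=[0;a_1,a_2,\dots]$ is a Herman number. For polynomials, the best previous results are as follows.

* The boundary is a Jordan curve through a critical point when $\theta$ has bounded type (Douady, Ghys, Herman, Zakeri, Shishikura, Zhang; see [Z11]). The same holds when $\log a_n=O(\sqrt n)$, by Petersen–Zakeri [PZ] in degree 2 and Zhang [Z14] in general.
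* Shishikura–Yang [SY] and Cheraghi [Ch] proved both conjectures for quadratic polynomials, and for the Inou–Shishikura class, when $\theta$ has sufficiently high type.
* Herman's condition forces a critical point on the boundary for unicritical polynomials [He] and for bicritical ones [CR].
* Dudko–Lyubich [DL] proved uniform a priori bounds for neutral quadratic polynomials. Lim [Li] has announced a forthcoming proof of the quadratic case based on them.
* Dudko–Luo–Zhang [DLZ] extended these bounds to polynomials with all critical points on the Siegel boundary. Together with Buff–Chéritat–Roesch [BCRo], this gave the optimality of Brjuno's condition. The two conjectures above are stated there as open (Conjecture III).

**Main Theorem.** *Let $f$ be a polynomial of degree at least 2, and let $\Delta$ be a Siegel disk of $f$ with period $p$ and rotation number $\theta$.*

*(a) $\partial\Delta$ is a Jordan curve.*

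*(b) $\partial\Delta$ contains a critical point of $f^p$ if and only if $\theta$ is a Herman number.*

*(c) Let $d=\deg f^p$, and scale $\Delta$ to have conformal radius 1. The linearizing map $\overline{\mathbb D}\to\overline\Delta$ has a modulus of continuity depending only on $d$ and $\theta$. If $\theta$ is not Herman, then $|(f^p)'|\ge\delta(d,\theta)>0$ on $\overline\Delta$.*

This removes both the high type hypothesis and the degree restriction from the theorem of [SY].

**Method and credits.** In §3 we prove a maximum principle in parameter space. It transfers bounds on holomorphic quantities from polynomials with all critical points on the Siegel boundary to all polynomials. A reduction of this kind, for the conformal radius, is the main result of [BCRo].

In §§4–5 we show that these special Siegel disks are uniformly quasiconformal images of explicit models. For one critical point the model is a version of the toy model of Buff–Chéritat–Rempe [BCRe]. For several we use the link between Blaschke products and lemniscates from [EKS].

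In §6 we analyse the models. Tracking heights through a tower and comparing them with Yoccoz's functions follows the spirit of [BCRe], [SY] and [Ch]. The proof is completed in §7.

## 2. Notation and quoted results

Fix $d\ge2$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$ unless stated otherwise. Write $e(w)=e^{2\pi iw}$ and $\|x\|=\operatorname{dist}(x,\mathbb Z)$. Let $\mathbb H$ and $\mathbb H^-$ be the upper and lower half-planes.

By complex conjugation we may assume $0<\theta<1/2$. Let $p_n/q_n$ be the convergents of $\theta$, with $q_0=1$. Put
$$l_{-1}=1,\qquad l_n=|q_n\theta-p_n|,\qquad \alpha_n=l_n/l_{n-1}.$$
Then $\frac12\le q_nl_{n-1}\le1$ and $l_{n+2}\le l_n/2$. The points $k\theta$ with $0\le k<q_n$ cut $\mathbb R/\mathbb Z$ into arcs with lengths in $[l_{n-1},2l_{n-1}]$. Those with $0\le k<q_n+q_{n+1}$ cut it into arcs of length at most $l_n$. Set
$$\mathcal B_n=\frac1{l_{n-1}}\sum_{k\ge n}l_{k-1}\log\frac1{\alpha_k}.$$
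The number $\theta$ is *Brjuno* if $\mathcal B_0<\infty$, or equivalently if $\sum q_n^{-1}\log q_{n+1}<\infty$. It is *eventually golden* if $a_n=1$ for all large $n$.

For a polynomial $f(z)=e(\theta)z+\cdots$, let $\phi_f(\zeta)=\zeta+\cdots$ be the formal solution of $\phi_f(e(\theta)\zeta)=f(\phi_f(\zeta))$. Let $r(f)$ be its radius of convergence. If $f$ is nonlinear and $r(f)>0$, then $\phi_f$ maps the disk of radius $r(f)$ conformally onto the Siegel disk $\Delta_f$. For $\theta$ of bounded type, $f$ is called *Zakeri* if all its critical points lie on $\partial\Delta_f$.

We use the following results.

**(A)** (Shishikura, Zhang [Z11].) If $\theta$ has bounded type and $2\le\deg f\le d$, then $\Delta_f$ is a $K(d,\theta)$-quasidisk with a critical point on its boundary.

**(B)** (Uniform bounds.) Let $f$ be Zakeri of degree $d$, with $\theta$ eventually golden. Parametrize $\partial\Delta_f$ by $\mathbb R/\mathbb Z$ using $\phi_f$. Let $I$ be an arc of length $l_n<1/3$, and let $3I$ be the concentric arc of length $3l_n$. Then the curves outside $\overline\Delta_f$ joining $I$ to $\partial\Delta_f\setminus3I$ form a family of extremal width at most $K_d$.

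For $d=2$ this is [DL, Theorem 1.1]. For $d\ge3$ it is the outer-geometry part of the uniform pseudo-Siegel bounds of [DLZ, Theorem A]. That theorem is phrased in terms of pseudo-Siegel disks, and we have restated the part we need in the form used in [DL].

**(C)** ([Y95] for $d=2$; [DLZ, Theorem I] with [BCRo] in general.) The rotation number of a polynomial Siegel disk is Brjuno.

**(D)** (Ghys [Gh].) If $\theta$ is Herman and $\partial\Delta_f$ is a Jordan curve, then $\partial\Delta_f$ contains a critical point.

**(E)** (Yoccoz [Y02].) Define
$$H_\alpha(x)=\begin{cases}e^x,&x\le\log\frac1\alpha,\\ \alpha^{-1}\big(x-\log\frac1\alpha+1\big),&x\ge\log\frac1\alpha.\end{cases}$$
This function is increasing, and $H_\alpha(x)\ge x+1$. A Brjuno number is Herman if and only if for every $m\ge0$ there is $n>m$ with $H_{\alpha_{n-1}}\circ\dots\circ H_{\alpha_m}(0)\ge\mathcal B_n$.

**(F)** (Yoccoz's lemma; see [dFdM].) Let $J_1,\dots,J_{a+1}$ be consecutive intervals, and put $J=J_1\cup\dots\cup J_a$. Let $T$ be a diffeomorphism on $J$ with negative Schwarzian derivative and $T(J_k)=J_{k+1}$. If $|J_1|,|J_a|\ge\sigma|J|$, then $|J_k|\asymp|J|/\min(k,a+1-k)^2$, with constants depending only on $\sigma$.

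**(G)** For compact $X\subset\mathbb C^D$, let $P(X)$ be the uniform closure of the polynomials on $X$. Every element of $P(X)$ attains its maximum modulus at a peak point of $P(X)$ (Bishop; see [Ga, Ch. II]). If $X$ is polynomially convex, then $\check H^k(X;\mathbb C)=0$ for $k\ge D$ [Hö, §2.7], and zero-free elements of $P(X)$ are invertible.

We use (B) and (C) as black boxes. For $d\ge3$ they come from recent preprints. For the maps $e(\theta)z+z^2$, our proof does not depend on [DLZ] or [BCRo].

## 3. A maximum principle

Let $D=d-1$. For $b\in\mathbb C^D$ put
$$f_{\theta,b}(z)=e(\theta)\int_0^z\prod_{j=1}^D(1-b_jt)\,dt .$$
Its critical points are the $1/b_j$ with $b_j\neq0$. In this section $\theta$ is fixed and has bounded type, and we write $f_b$, $\phi_b$, $\Delta_b$, $r(b)$.

The coefficient $c_k(b)$ of $\zeta^k$ in $\phi_b$ is a homogeneous polynomial of degree $k-1$. Hence $\phi_{tb}(\zeta)=\phi_b(t\zeta)/t$ and $r(tb)=r(b)/|t|$. By the coefficient bound for univalent functions,
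$$\mathcal K_\theta:=\{b:r(b)\ge1\}=\{b:|c_k(b)|\le k\text{ for all }k\}.$$
By Koebe's theorem $|b_j|\le4$ on this set. So $\mathcal K=\mathcal K_\theta$ is compact and polynomially convex.

**Proposition 1.** *Every $F\in P(\mathcal K)$ attains its maximum modulus at a point $b$ such that $r(b)=1$ and $f_b$ is Zakeri of degree $d$.*

*Proof.* **Step 1: continuity.** Let $\Sigma=\{r=1\}$. Siegel's theorem bounds $r$ below on the unit sphere, so $0\notin\overline\Sigma$.

Given $b^0\ne0$, there is $R$ such that $|f_b(z)|>|z|$ on $|z|=R$ for all $b$ near $b^0$. Then no invariant curve in $\Delta_b$ has maximal modulus $R$, so $\Delta_b\subset\{|z|<R\}$. By compactness of $\overline\Sigma$, the disks $\Delta_b$ with $b\in\Sigma$ are uniformly bounded.

By (A), the maps $\phi_b$ with $b\in\Sigma$ are therefore equicontinuous on $\overline{\mathbb D}$. By scaling, $(b,\zeta)\mapsto\phi_b(\zeta)$ is continuous on $\mathcal K\times\overline{\mathbb D}$. It is a uniform limit there of polynomials, namely truncations of $\phi_b(t\zeta)/t$ with $t\uparrow1$.

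By (A), a point $b\in\mathcal K$ lies in $\Sigma$ if and only if $b_j\phi_b(\zeta)=1$ for some $j$ and some $|\zeta|=1$. So $\Sigma$ is compact. It meets each ray from the origin exactly once. Thus $\mathcal D=\mathcal K\setminus\Sigma$ is open, with boundary $\Sigma$.

**Step 2: polynomially convex faces.** By (G), it suffices to show that every peak point $b^0$ is as claimed. Certainly $b^0\in\Sigma$. Let
$$\mathcal J=\{j: b^0_j\phi_{b^0}(\zeta)=1\text{ for some }|\zeta|=1\},$$
and suppose that $|\mathcal J|\le D-1$. Choose a small closed ball $U$ about $b^0$ and proper closed arcs $A_j\subset\partial\mathbb D$ with these properties:

* for $j\notin\mathcal J$ and $b\in U\cap\mathcal K$, the equation $b_j\phi_b(\zeta)=1$ has no solution on $\partial\mathbb D$;
* for $j\in\mathcal J$ and $b\in U\cap\mathcal K$, any solution lies in $A_j$, and $b_j\ne0$ on $U$.

For $j\in\mathcal J$ let $X_j$ be the compact set of $b\in U\cap\mathcal K$ for which a solution $\zeta(b)$ exists. Then $\Sigma\cap U=\bigcup_{j\in\mathcal J}X_j$.

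We claim that $X_j$ equals its polynomial hull $\widehat X_j\subset U\cap\mathcal K$. Put $\lambda=e(\theta)$. On $X_j$,
$$\frac1n\sum_{k<n}\lambda^{-k}f_b^k(1/b_j)=\frac1n\sum_{k<n}\lambda^{-k}\phi_b(\lambda^k\zeta(b))\longrightarrow\zeta(b).$$
The convergence is uniform, by the polynomial approximation in Step 1. The functions on the left are holomorphic near $U$, so they belong to $P(U)$. They therefore converge uniformly on $\widehat X_j$ to an extension $\zeta\in P(\widehat X_j)$.

This extension takes values in $A_j$, because a proper arc is polynomially convex. The function $b_j\phi_b(\zeta(b))-1$ belongs to $P(\widehat X_j)$ and vanishes on $X_j$, so it vanishes on $\widehat X_j$. This proves the claim.

**Step 3: topology.** Since $b^0$ is a peak point, there is a polynomial $Q$ with $|Q(b^0)|>1$ and $|Q|<1$ on $\mathcal K\setminus U$. Put
$$X=\big(\mathcal K\cap\{|Q|\le1\}\big)\cup\bigcup_{j\in\mathcal J}X_j .$$
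The nonempty bounded open set $\mathcal D\cap\{|Q|>1\}$ misses $X$, and its boundary lies in $X$. So $X$ separates $\mathbb C^D$. Alexander duality gives $\check H^{2D-1}(X)\ne0$.

On the other hand, intersections of polynomially convex sets are polynomially convex. By (G), the Mayer–Vietoris sequence and induction, a union of $m$ polynomially convex compact sets has $\check H^k=0$ for $k\ge D+m-1$. For $X$ we have $m\le D$, so $\check H^{2D-1}(X)=0$. This is a contradiction. ∎

## 4. The outer harmonic measure

In this section $f$ is Zakeri of degree $d$, $\theta$ is eventually golden, and $r(f)=1$. Write $\Delta=\Delta_f$ and $\phi=\phi_f$. Let $\psi:\mathbb C\setminus\mathbb D\to\mathbb C\setminus\Delta$ be an exterior Riemann map. Choose an increasing homeomorphism $h$ of $\mathbb R$, commuting with $x\mapsto x+1$, such that
$$\phi(e(x))=\psi(e(h(x))).$$
Let $\phi(e(x_1)),\dots,\phi(e(x_s))$ be the distinct critical points, where $x_j\in[0,1)$ and $1\le s\le d-1$. Put
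$$m_n(x)=h(x+l_n)-h(x-l_n),$$
$$\kappa_n(x)=1+\frac1{l_n}\operatorname{dist}\Big(x,\ \{x_1,\dots,x_s\}+\tfrac1{q_n}\mathbb Z\Big).$$
The function $\kappa_n$ is $1/l_n$-Lipschitz, and $1\le\kappa_n\le1+1/\alpha_n$.

**Lemma 2.** *Intersecting closed intervals of length $l_n$ have $h$-images of comparable length. Consequently $m_n(x)\asymp m_n(x')$ when $|x-x'|\lesssim l_n$. Moreover, there is $\nu=\nu(d)<1$ with $m_n\lesssim\nu^{n-k}m_k$ for $-1\le k\le n$.*

*Proof.* Let $\omega$ be the harmonic measure of an arc $J\subset\partial\Delta$ in the exterior of $\overline\Delta$. The harmonic function $w\mapsto\sum_{f(z)=w}\omega(z)$ dominates the harmonic measure of $f(J)$. Evaluating at $\infty$ gives
$$|h(I+\theta)|\le d\,|h(I)|\quad\text{for every interval }I.\tag{1}$$

Let $|I|=l_n$. The case $n=-1$ is trivial. If $n\ge0$ and $l_n>1/8$, then $q_n+q_{n+1}<16$. The intervals $I+k\theta$ with $0\le k<16$ then cover the circle, and (1) gives $|h(I)|\asymp1$.

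Suppose $l_n\le1/8$. Let $E$ be the closed arc complementary to $3I$, and let $I'$ be an interval of length $l_n$ adjacent to $I$. Some $k\in\{1,2\}$ satisfies $\|k\theta\|\ge2l_n$. So $I-k\theta\subset E$, and (1) gives $|h(E)|\ge d^{-2}|h(I)|$.

Semicircles in $\mathbb H^-$ around $h(I')$ give a family of curves joining $I$ to $E$. Its width is at least
$$\frac1\pi\log\frac{\min(|h(I)|,|h(E)|)}{|h(I')|}.$$
By (B), $|h(I')|\gtrsim|h(I)|$. The first two assertions follow. Since $l_n\ge2l_{n+2}$, they give $m_n\ge(1+c)m_{n+2}$ with $c=c(d)>0$. This proves the last assertion. ∎

**Proposition 3.** *For all $n\ge0$ and $x\in\mathbb R$, we have $m_n(x)\asymp m_{n-1}(x)/\kappa_n(x)^2$.*

*Proof.* Put $q=q_n$. The critical points of $f^q$ on $\partial\Delta$ have angles
$$C_n=\{x_j-k\theta:\ 1\le j\le s,\ 0\le k<q\}+\mathbb Z .$$
Since $|k\theta-kp_n/q|<l_n$ for $0\le k<q$, we have $\kappa_n(x)\asymp1+\operatorname{dist}(x,C_n)/l_n$.

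Define $T(h(x))=h(x+q\theta-p_n)$ and $S=T^{-1}$. Call the points of $T(h(C_n))$ *singular*.

**Step 1: the Schwarzian derivative.** All critical values of $f^q$ lie on $\partial\Delta$. By monodromy and reflection, the restriction of $S$ to any interval free of singular points extends holomorphically to both half-planes. The extension preserves each half-plane and satisfies
$$f^q\circ\psi\circ e\circ S=\psi\circ e\quad\text{on }\mathbb H^-.\tag{2}$$
It is not Möbius, because $f^q$ does not map the exterior of $\overline\Delta$ into itself.

Nevanlinna's representation gives $S'(X)=a+\int(t-X)^{-2}d\mu(t)$ with $a\ge0$ and $\mu\ge0$. By Cauchy–Schwarz, $2S'S'''>3(S'')^2$. Hence $T$ has negative Schwarzian derivative off $h(C_n)$.

**Step 2: $m_n(c)\asymp m_{n-1}(c)$ for $c\in C_n$.** Suppose that $m_n(c)/m_{n-1}(c)\to0$ along a sequence of choices of $(f,n,c)$. Normalize $\psi$ and $h$ so that $h(c)=0$. By Lemma 2,
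$$S(X)/X\asymp1\quad\text{for real }X\text{ with }|X|\ge C\,m_n(c).\tag{3}$$

The interval $h([c-l_{n-1},c+l_{n-1}])$ contains at most $3s$ singular points. So we can choose scales $\varrho$ and numbers $R\to\infty$ such that
$$m_n(c)/\varrho\to0,\qquad \varrho/m_{n-1}(c)\to0,$$
and there is no singular point with $\varrho/R\le|X|\le R\varrho$. In particular $\varrho\to0$.

Let $S_\pm$ be the extensions of $S$ from the intervals around $\pm\varrho$. By (3), along a subsequence $S_\pm(\varrho w)/\varrho$ converge to maps $\widehat S_\pm$ that preserve both half-planes. They are analytic on the positive and the negative real axis respectively, and $\widehat S_\pm(X)/X\asymp1$ there.

By Nevanlinna's representation, $\widehat S_\pm(w)/w$ has a positive limit as $w\to\infty$ in the sector $|\arg(\pm w)|\le3\pi/4$. So for large $y$ both maps take the value $-iy$ in $\mathbb H^-$.

By Hurwitz's theorem, far along the sequence we have $S_+(w)=S_-(w')$ for some $w,w'\in\mathbb H^-$ tending to $0$. By (2), $w=w'$. Uniqueness of lifts then gives $S_+=S_-$ on $\mathbb H^-$.

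Let $\gamma$ be the lower semicircle from $-\varrho$ to $\varrho$. Close up each of the arcs $\psi(e(S_+(\gamma)))$ and $\psi(e(\gamma))$ by two internal rays of $\Delta$. By (2), $f^q$ maps the first Jordan curve homeomorphically onto the second. By the argument principle, $f^q$ is univalent inside the first curve. But $S(-\varrho)<0<S(\varrho)$, so this curve surrounds the critical point $\phi(e(c))$ of $f^q$. This is a contradiction.

**Step 3.** By Step 2 and Lemma 2, the proposition holds within distance $10l_n$ of $C_n$. Let $(c,c')$ be a gap of $C_n$ of length greater than $10l_n$. Its length is at most $2l_{n-1}$, so $m_{n-1}\asymp m_{n-1}(c)$ on it.

Consider the intervals $h([c+kl_n,c+(k+1)l_n])$ contained in the image of the open gap. The first one, the last one and their total union all have length comparable to $m_{n-1}(c)$. Step 1 and (F) now give the estimate on this gap. ∎

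## 5. A quasiconformal model

For $y\ge0$ put
$$G_n(y)=\log\big(1+\min(y,l_{n-1})/l_n\big).$$
This function is nondecreasing and concave. For $A\ge1$ it satisfies $G_n(Ay)\le G_n(y)+\log A$.

Let $\theta$ be any Brjuno number, and define $\kappa_n$ as in §4 from arbitrary angles $x_1,\dots,x_s$. A *tower* is a sequence of univalent maps $\Phi_n:\mathbb H\to\mathbb H$, $n\ge0$, that commute with $w\mapsto w+1$ and satisfy the following for $w=x+iy$:

* **(T1)** $|\operatorname{Re}\Phi_n(w)-x|\lesssim l_{n-1}$.
* **(T2)** $l_{n-1}\le\operatorname{Im}\Phi_n(w)-y\lesssim l_{n-1}\big(1+\log\frac1{\alpha_n}\big)$.
* **(T3)** If $y\ge l_n$, then $\operatorname{Im}\Phi_n(w)-y\asymp l_{n-1}\big(1+\log\kappa_n(x)+G_n(y)\big)$.

The implied constants are fixed once and for all as those produced in Proposition 4.

Write $\Phi_{n,k}=\Phi_n\circ\dots\circ\Phi_k$, which is the identity if $k=n-1$. For a suitable $C=C(d)$ put
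$$\tau_n=C\sum_{k>n}l_{k-1}\big(1+\log\tfrac1{\alpha_k}\big).$$
Then
$$|\Phi_{n+1,k}(w)-w|\le\tau_n-\tau_k,\qquad|\operatorname{Re}(\Phi_{n+1,k}(w)-w)|\lesssim l_n.\tag{4}$$
The bound on the real part implies
$$|\Phi_{n+1,k}'(w)-1|\lesssim l_n/\operatorname{Im}w.\tag{5}$$
Hence the limits $\Phi_{n,\infty}$ exist on $\mathbb H$. The map $\Phi:=\Phi_{0,\infty}$ satisfies
$$|\Phi(w)-\Phi_{0,n}(w)|\lesssim(1+1/\operatorname{Im}w)\,\tau_n.\tag{6}$$

For $k>n$, the map $\Phi_{n+1,k}$ sends $\mathbb H$ into $\mathbb H+il_n$. By Schwarz–Pick, its derivative in the hyperbolic metric of $\mathbb H$ satisfies
$$\|D\Phi_{n+1,k}(w)\|\le1-l_n/\operatorname{Im}\Phi_{n+1,k}(w).\tag{7}$$

**Proposition 4.** *Let $f$ be as in §4. There are a tower for $\theta$, whose maps $\Phi_{n,\infty}$ extend continuously to $\overline{\mathbb H}$, and a $K(d)$-quasiconformal homeomorphism $\chi$ of $\mathbb C$ fixing $0$, such that*
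$$\phi_f(e(w))=\chi\big(e(\Phi(w))\big)\qquad(w\in\overline{\mathbb H}).$$
*There is also $C_*=C_*(d)$ such that, for all $n$ and $j$,*
$$l_n\le\operatorname{Im}\Phi_{n+1,\infty}(x_j)\le C_*l_n.\tag{8}$$

*Proof.* **Step 1: a lemniscate.** Fix $n$ and let $\epsilon=q_nl_n\in[\alpha_n/2,\alpha_n]$. Put
$$\zeta_j=e(q_nx_j+i\epsilon),\qquad B(\zeta)=\prod_{j=1}^s\frac{\zeta-\zeta_j}{1-\bar\zeta_j\zeta}.$$
For $\zeta=e(t+iv)\in\overline{\mathbb D}$ put
$$R(\zeta)=1+\frac{\min_j\|t-q_nx_j\|+\min(v,1)}{\epsilon}.$$
We have $\min_j|1-\bar\zeta_j\zeta|\asymp\epsilon R(\zeta)$ and $1-|\zeta_j|^2\asymp\epsilon$. Therefore
$$|B-B(0)|\lesssim1/R\ \text{ on }\overline{\mathbb D},\qquad|B'|\asymp1/(\epsilon R^2)\ \text{ on }\partial\mathbb D.\tag{9}$$

Let $\beta$ be an analytic circle diffeomorphism with $\beta(\zeta)^s=B(\zeta)$. Conformal welding gives an analytic Jordan domain $\Omega$ and conformal maps
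$$M:\overline{\mathbb D}\to\overline\Omega,\qquad\Psi:\mathbb C\setminus\mathbb D\to\mathbb C\setminus\Omega,$$
with $M=\Psi\circ\beta$ on $\partial\mathbb D$. Normalize so that $M(0)=0$ and $\Psi'(\infty)=1$. Then $\overline\Omega$ has capacity 1, so $|M|\le4$.

The functions $B\circ M^{-1}$ and $(\Psi^{-1})^s$ glue to a monic polynomial $Q$ of degree $s$, and $\partial\Omega=\{|Q|=1\}$. This curve meets each line in at most $2s$ points, so $\arg z$ has bounded oscillation along it. By the maximum principle, suitable branches satisfy
$$|\arg(M(\zeta)/\zeta)|\lesssim1,\qquad|\arg(\Psi(z)/z)|\lesssim1.\tag{10}$$
The second branch is the one vanishing at $\infty$.

Let $\rho>0$ be a small absolute constant. The function $U(\zeta)=\log|\zeta/(\rho M(\zeta))|$ is harmonic on $\mathbb D$, and $U\ge\log\frac1{4\rho}\ge2\pi$. We claim that
$$U\asymp1+\log R\ \text{ for }v\ge\epsilon,\qquad U\lesssim1+\log(1/\epsilon)\ \text{ on }\overline{\mathbb D}.\tag{11}$$

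First suppose $\epsilon\le v\le1$. By (9), the continuum $M([0,\zeta])$ lies in $\{|Q-Q(0)|\le C/R(\zeta)\}$, a set of capacity $(C/R(\zeta))^{1/s}$. So $|M(\zeta)|\lesssim R(\zeta)^{-1/s}$. Together with $U\ge2\pi$, this gives the lower bound.

For the upper bound, the zeros $M(\zeta_j)$ of $Q$ have modulus at most 4, and their product has modulus $|B(0)|\ge e^{-2\pi s}$. Hence $U(\zeta_j)\lesssim1$. Koebe's estimate for $\zeta M'/M$ gives $|\nabla U|\lesssim1/v$ in the coordinate $t+iv$.

Start at the $\zeta_j$ nearest in angle to $\zeta$. Move vertically to height $\max(v,\|t-q_nx_j\|)$, then horizontally, then vertically to $t+iv$. Integrating along this path gives $U(\zeta)\lesssim1+\log R(\zeta)$.

For $v\ge1$ we have $R\asymp1/\epsilon$, and the maximum principle applied on the circle $v=1$ gives both bounds. Finally, $U\le U(0)+\log4$ by Koebe's theorem. This proves (11).

**Step 2: the tower and its layers.** Using the branch in (10), define on $\overline{\mathbb H}$
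$$\Phi_n(w)=w+\frac1{2\pi iq_n}\log\frac{\rho M(\zeta)}{\zeta},\qquad\zeta=e(q_nw).$$
This is an injective lift of $\rho M$ under $w\mapsto e(q_nw)$. For $w=x+iy$ we have
$$\operatorname{Im}\Phi_n(w)=y+\frac{U(\zeta)}{2\pi q_n},\qquad R(\zeta)=\kappa_n(x)+\frac{\min(y,1/q_n)}{l_n}.$$
So (10) and (11) give (T1)–(T3).

By the maximum principle, $|\Psi(z)-z|\le5$. Hence $\rho\Psi(z/\rho)$ is $O(\rho)$-close to the identity in $C^1$ on $|z|\ge1/2$. Interpolate it with the identity on $1/2\le|z|\le1$, using a fixed cutoff function. For small $\rho$ this gives a 2-quasiconformal homeomorphism from $\{\rho\le|z|\le1\}$ onto $\overline{\mathbb D}\setminus\rho\Omega$.

Put $t_0=\frac1{2\pi}\log\frac1\rho$. Lift this homeomorphism to
$$\Lambda_n:\Pi_n=\{0\le\operatorname{Im}w\le t_0/q_n\}\longrightarrow\overline{\mathbb H}\setminus\Phi_n(\mathbb H),\qquad\Lambda_n|_{\mathbb R}=\mathrm{id}.$$
By (10), $|\operatorname{Re}(\Lambda_n(w)-w)|\lesssim l_{n-1}$.

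Define $\sigma_n:\mathbb R\to\mathbb R$ by $\Lambda_n(\sigma_n(x)+it_0/q_n)=\Phi_n(x)$. This is a lift of $\beta$. By (9) and (T1),
$$\sigma_n'(x)\asymp\frac{l_{n-1}}{l_n\,\kappa_n(x)^2},\qquad|\sigma_n(x)-x|\lesssim l_{n-1}.\tag{12}$$

**Step 3: convergence up to the boundary.** In this step constants may depend on $\theta$, which has bounded type. Thus $l_{n-1}\asymp l_n\asymp\tau_n$. We claim that for fixed $A$ and $m$,
$$\sup_{x\in\mathbb R}\operatorname{diam}\Phi_{m,n}\big(\{w\in\overline{\mathbb H}:|w-x|\le Al_n\}\big)\to0\quad\text{exponentially in }n.\tag{13}$$

Indeed, $\Phi_n$ maps this half-disk into a rectangle of bounded hyperbolic diameter at height comparable to $l_n$. By (4), the image of the rectangle under $\Phi_{k,n-1}$ has height $O(l_{k-1})$. By (7), each successive map contracts hyperbolic length by a definite factor. This proves (13).

It follows that $\Phi_{m,n}$ converges uniformly on $\mathbb R$ as $n\to\infty$. By the maximum principle it converges uniformly on $\overline{\mathbb H}$.

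**Step 4: layers outside the Siegel disk.** For $n\ge-1$ put
$$h_n(x)=\frac1{2l_n}\int_{x-l_n}^{x+l_n}h,\qquad\eta_n(X)=\min_{-1\le k\le n}\ \inf_{x}\ \nu^{n-k}\big(m_k(x)+|X-h(x)|\big).$$
Then $h_n'=m_n/(2l_n)$, the map $h_{-1}$ is a translation, and $\eta_{-1}=2$. Each $\eta_n$ is periodic and 1-Lipschitz, and $\eta_n\le\nu\eta_{n-1}$.

By Lemma 2, $\inf_x\big(m_k(x)+|h(x_0)-h(x)|\big)\asymp m_k(x_0)$; to see this, treat $|x-x_0|\le l_k$ and $|x-x_0|>l_k$ separately. Hence $\eta_n\circ h\asymp m_n$.

For $n\ge0$ and $w=u+i\,t\,t_0/q_n\in\Pi_n$, where $0\le t\le1$, define $E_n(w)=X+iY$ by
$$X=(1-t)h_{n-1}(u)+t\,h_n(\sigma_n^{-1}(u)),\qquad Y=-(1-t)\eta_{n-1}(X)-t\,\eta_n(X).$$
This is a homeomorphism from $\Pi_n$ onto the layer between the graphs of $-\eta_{n-1}$ and $-\eta_n$. It factors as $(u,t)\mapsto(X,t)\mapsto(X,Y)$.

Let $m=m_{n-1}(u)$. By (12), $h^{-1}(X)=u+O(l_{n-1})$. Proposition 3, Lemma 2 and (12) give the partial derivatives of the two factors almost everywhere:
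$$X_u\asymp m/l_{n-1},\qquad|X_t|\lesssim m,\qquad|Y_X|\le1,\qquad Y_t\asymp m.$$
Since $\Pi_n$ has height comparable to $l_{n-1}$, the map $E_n$ is $K(d)$-quasiconformal.

Put $\gamma_n(x)=h_n(x)-i\eta_n(h_n(x))$. The boundary values of $E_n$ are
$$E_n(x)=\gamma_{n-1}(x),\qquad E_n(\sigma_n(x)+it_0/q_n)=\gamma_n(x).$$

**Step 5: gluing.** On the $n$-th layer define
$$\Theta=\Phi_{0,n-1}\circ\Lambda_n\circ E_n^{-1}.$$
Both definitions along $\gamma_n$ give $\Theta(\gamma_n(x))=\Phi_{0,n}(x)$. Extend $\Theta$ below $\gamma_{-1}$ by a translation. The result is a $K(d)$-quasiconformal embedding of $\mathbb H^-$ commuting with $w\mapsto w+1$. The dilatation does not accumulate, because $\Phi_{0,n-1}$ is conformal.

Let $w\in\Pi_n$ and $u=\operatorname{Re}w$. As $n\to\infty$, we have $E_n(w)-h(u)\to0$ uniformly. By (13), also $\Theta(E_n(w))-\Phi(u)\to0$ uniformly. So $\Theta$ extends continuously to $\mathbb R$, with $\Theta\circ h=\Phi$.

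We can therefore define a continuous map $\Xi:\mathbb C\to\mathbb C$ by $\Xi(0)=0$ and
$$\Xi(\phi(e(w)))=e(\Phi(w))\quad(w\in\overline{\mathbb H}),\qquad\Xi(\psi(e(w)))=e(\Theta(w))\quad(w\in\mathbb H^-).$$
It is $K(d)$-quasiconformal on each side of $\partial\Delta$, with finite energy near $\partial\Delta$.

By (A), $\partial\Delta$ is a quasicircle. So it has zero area and is removable for continuous $W^{1,2}$ functions. Thus $\Xi$ is $K(d)$-quasiregular. It has degree one at infinity, so it is a homeomorphism. Take $\chi=\Xi^{-1}$.

**Step 6: the critical points.** Let $y_n=\operatorname{Im}\Phi_{n+1,\infty}(x_j)/l_n\ge1$. Then $y_*=\sup_ny_n$ is finite, since $\theta$ has bounded type.

We have $\kappa_n(x_j)=1$. So (4) and (T3) give
$$y_{n-1}\le\alpha_ny_n+C(1+\log(1+y_n)),\qquad C=C(d).$$
Apply this twice and use $\alpha_{n-1}\alpha_n\le1/2$. We get $y_*\le y_*/2+2C(1+\log(1+y_*))$, which proves (8). ∎

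## 6. Towers with a Brjuno rotation number

**Proposition 5.** *Let $\theta$ be Brjuno.*

*(i) For every $\varepsilon>0$ there is $y_0=y_0(\varepsilon,d,\theta)>0$ such that every tower for $\theta$ satisfies*
$$|\Phi(x+iy)-\Phi(x+iy')|\le\varepsilon\qquad(x\in\mathbb R,\ 0<y'<y\le y_0).$$

*(ii) If $\theta$ is not Herman, there is $m=m(d,\theta)\ge0$ such that every tower for $\theta$ satisfies $\operatorname{Im}\Phi_{m+1,\infty}\ge2C_*l_m$ on $\mathbb H$.*

*Proof.* **Step 1: an exact recursion.** For $w=x+iy\in\mathbb H$ put
$$w_n=\Phi_{n+1,\infty}(w),\qquad Y_n=\operatorname{Im}w_n,\qquad g_n=1+\log\kappa_n(x).$$
Then $Y_n\ge l_n$, $Y_n\to y$ and $|\operatorname{Re}w_n-x|\lesssim l_n$. In particular $\kappa_n(\operatorname{Re}w_n)\asymp\kappa_n(x)$. By (T3) there is $A=A(d)\ge1$ with
$$A^{-1}\le\frac{Y_{n-1}-Y_n}{l_{n-1}(g_n+G_n(Y_n))}\le A.$$

Define $Z_n=Z_n(y)$ by
$$Z_{n-1}=Z_n+l_{n-1}\big(g_n+G_n(Z_n)\big),\qquad\lim_{n\to\infty}Z_n=y.\tag{14}$$
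This has a unique solution, which is increasing in $y$. Indeed, $G_n(Z_n)=\log(1+1/\alpha_n)$ as soon as $l_{n-1}\le y$, and the resulting series converges because $\theta$ is Brjuno.

Choose $A'>1$ with $A(1+\log A')\le A'$. We claim that
$$Z_n/A'\le Y_n\le A'Z_n\quad\text{for all }n.\tag{15}$$
This holds for large $n$. If it holds for $n$, then $|G_n(Y_n)-G_n(Z_n)|\le\log A'$. Since $g_n\ge1$, the increments $Y_{n-1}-Y_n$ and $Z_{n-1}-Z_n$ are then within a factor $A(1+\log A')\le A'$ of each other. So (15) holds for $n-1$.

**Step 2: the worst angle.** Let $Z_n^0(y)$ solve (14) with every $g_n$ replaced by 1, and put $Z_n^*=\lim_{y\downarrow0}Z_n^0(y)$. These quantities do not depend on $x$ or on the tower. For $0<y'<y$ we have
$$Z_n(y')\ge Z_n^0(y'),\qquad Z_n(y)-Z_n(y')\le Z_n^0(y)-Z_n^0(y').\tag{16}$$
Both inequalities hold for large $n$, where the two differences equal $y-y'$. Both pass from $n$ to $n-1$, because $G_n$ is nondecreasing and concave.

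Given $m$, choose $y^{(m)}\in(0,\tau_m]$ with $Z_m^0(y^{(m)})-Z_m^*\le l_m$. Let $w=x+iy$ and $w'=x+iy'$, with $0<y'<y\le y^{(m)}$. Since $Z_m\ge l_m$, (16) gives $Z_m(y)\le2Z_m(y')$.

By (15), the points $w_m$ and $w'_m$ have comparable heights. Both heights are at least $l_m$, and the real parts differ by $O(l_m)$. Therefore
$$\text{the segment }[w_m,w'_m]\text{ has hyperbolic length }O(1).\tag{17}$$

**Step 3: proof of (i).** Suppose $k>n$ and $0<\operatorname{Im}\xi\le l_n$. Put $Y=\operatorname{Im}\Phi_{n+1,k}(\xi)$. By (5) and (7),
$$\|D\Phi_{n+1,k}(\xi)\|\le\min\big(Cl_n/Y,\ 1-l_n/Y\big)\le\vartheta:=\frac C{C+1}<1.$$

Choose $-1=n_0<n_1<\cdots$ with $2\tau_{n_{j+1}}\le l_{n_j}$. Take $m=n_k$ in (17). By (4), for $n\le m$ the image of the segment under $\Phi_{n+1,m}$ has height at most $2\tau_n$. So each of the $k$ blocks $\Phi_{n_j+1,n_{j+1}}$ contracts its hyperbolic length by $\vartheta$.

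The final image joins $\Phi(w)$ to $\Phi(w')$ and has height at most $2\tau_{-1}$. Hence $|\Phi(w)-\Phi(w')|\lesssim\vartheta^k\tau_{-1}$. Taking $k$ large proves (i).

**Step 4: proof of (ii).** By (15) and (16), $Y_m\ge Z_m^*/A'$. So it suffices to show that $\theta$ is Herman whenever $L=\sup_nZ_n^*/l_n$ is finite.

Put $z_n(y)=Z_n^0(y)/l_n$. Then
$$z_{n-1}=\alpha_nz_n+1+\log\big(1+\min(z_n,1/\alpha_n)\big)\ge H_{\alpha_n}^{-1}(z_n).$$
The inequality holds because $H_\alpha^{-1}(z)$ equals $\log z$ for $z\le1/\alpha$, and $\alpha z+\log\frac1\alpha-1$ otherwise.

Given $m\ge0$, take $k\ge m+L$, and take $y>0$ with $z_k(y)\le L+1$. Then
$$H_{\alpha_k}\circ\dots\circ H_{\alpha_m}(0)\ge k-m+1\ge z_k(y).$$
By induction, for every $n>k$,
$$H_{\alpha_{n-1}}\circ\dots\circ H_{\alpha_m}(0)\ge z_{n-1}(y)\ge y/l_{n-1}.$$
Since $l_{n-1}\mathcal B_n\to0$, the right side eventually exceeds $\mathcal B_n$. By (E), $\theta$ is Herman. ∎

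## 7. Proof of the Main Theorem

Fix a Brjuno number $\theta$ and put $\theta_N=[0;a_1,\dots,a_N,1,1,\dots]$. A superscript $N$ refers to $\theta_N$. We have $q_n^N=q_n$ for $n\le N$, and $q^N_{n+1}\le2q_n^N$ for $n\ge N$. Also $q_n^N\ge2^{(n-1)/2}$ for all $n$. Hence the numbers
$$t_m:=\sup_N\sum_{n\ge m}\frac{1+\log q^N_{n+1}}{q^N_n}$$
are finite and tend to $0$. Moreover $\tau_n^N\lesssim t_{n+1}$.

**Lemma 6.** *There is a function $\omega$, depending only on $d$ and $\theta$, with $\omega(r)\to0$ as $r\uparrow1$ and with the following property. Let $b_N\in\mathcal K_{\theta_N}$, $f_N=f_{\theta_N,b_N}$ and $\phi_N=\phi_{f_N}$. Then for $|\zeta|=1$ and $0<r<r'<1$,*
$$\limsup_N|\phi_N(r\zeta)-\phi_N(r'\zeta)|\le\omega(r).$$
*If $\theta$ is not Herman, then also*
$$\liminf_N|f_N'(\phi_N(r\zeta))|\ge\delta(d,\theta)>0.$$

*Proof.* For fixed $N$, $r$, $r'$ and $\zeta$, the functions
$$b\mapsto\phi_b(r\zeta)-\phi_b(r'\zeta),\qquad b\mapsto1/f_b'(\phi_b(r\zeta))$$
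belong to $P(\mathcal K_{\theta_N})$. For the second we use (G). By Proposition 1, in proving either inequality we may assume that each $f_N$ is Zakeri of degree $d$ with $r(f_N)=1$.

Let $(\Phi_n^N)$ and $\chi_N$ be given by Proposition 4. The map $\chi_N$ fixes $0$. It sends a point of modulus between $\frac12e^{-2\pi\tau^N_{-1}}$ and $\frac12$ to $\phi_N(1/2)$, whose modulus lies in $[2/9,2]$. So the $\chi_N$ lie in a compact family of quasiconformal homeomorphisms that depends only on $d$ and $\theta$.

Pass to a subsequence realizing the upper or lower limit. Pass to a further subsequence along which $s$ is constant and the maps $\chi_N$, the angles $x_j^N$ and each $\Phi_n^N$ converge. Call the limits $\chi$, $x_j$ and $\Phi_n$. The maps $\Phi_n$ form a tower for $\theta$. By (6), $\Phi^N\to\Phi$ on $\mathbb H$, so
$$\phi_N(e(w))\to\chi(e(\Phi(w)))\qquad(w\in\mathbb H).$$
The first inequality follows from Proposition 5(i) and the equicontinuity of the family of maps $\chi$ on $\overline{\mathbb D}$.

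Suppose $\theta$ is not Herman, and take $m$ from Proposition 5(ii). The map $\Phi_{0,m}$ descends under $e$ to a univalent map $g:\mathbb D\to\mathbb D$ with $g(0)=0$ and $|g'(0)|\ge e^{-2\pi\tau_{-1}}$.

By (8), after passing to a subsequence, each critical point of $f_N$ converges to a point $\chi(g(\xi_j))$ with
$$e^{-2\pi C_*l_m}\le|\xi_j|\le e^{-2\pi l_m}.$$
By Proposition 5(ii), $\phi_N(r\zeta)$ converges to a point $\chi(g(\xi))$ with $|\xi|\le e^{-4\pi C_*l_m}$.

By Koebe's theorem and compactness, $|\chi(g(\xi))-\chi(g(\xi_j))|$ is bounded below and $|\chi(g(\xi_j))|$ is bounded above. Both bounds depend only on $d$ and $\theta$. Finally, $|f_N'(z)|=\prod_c|1-z/c|$, where $c$ runs over the critical points with multiplicity. The second inequality follows. ∎

We also need a known stability property of Siegel disks (compare Risler [Ri]). We include a proof by Brjuno's counting argument.

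**Lemma 7.** *For $b\ne0$, we have $\liminf_Nr(f_{\theta_N,b})\ge r(f_{\theta,b})$.*

*Proof.* Let $\phi$ linearize $f_{\theta,b}$, and let $0<R<r(f_{\theta,b})$. The maps
$$F_N(z)=R^{-1}\phi^{-1}\big(f_{\theta_N,b}(\phi(Rz))\big)$$
converge uniformly on $\overline{\mathbb D}$ to a rotation. So their nonlinear Taylor coefficients are bounded by numbers $\varepsilon_N\to0$.

Let $L_N$ be the formal linearizer of $F_N$. Its $k$-th coefficient is a sum over planar rooted trees with $k$ leaves in which each internal vertex has at least two children. An internal vertex with $j$ descendant leaves contributes a factor of modulus at most $\varepsilon_N/(4\|(j-1)\theta_N\|)$.

Call such a vertex *$n$-bad* if $\|(j-1)\theta_N\|<1/(4q_n^N)$. An $n$-bad vertex has more than $q_n^N$ leaves, and the leaf counts of two nested $n$-bad vertices differ by at least $q_n^N$. In the forest formed by the $n$-bad vertices, at most $k/q_n^N$ vertices therefore have zero or one child. The remaining vertices are no more numerous than the childless ones. So there are at most $2k/q_n^N$ vertices that are $n$-bad.

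Fix $m$ and let $N\ge m$. A tree with $v$ internal vertices then contributes at most $(\varepsilon_Nq_m)^ve^{2kt_m}$. So $L_N(z)$ is majorized by $W(e^{2t_m}z)$, where
$$W(z)=z+\varepsilon_Nq_m\frac{W(z)^2}{1-W(z)}.$$
For fixed $x\in(0,1)$ and large $N$, the series $W$ converges at $x$ and $W(x)<1$.

Thus the linearizer $\phi(RL_N(z/R))$ of $f_{\theta_N,b}$ converges for $|z|<Rxe^{-2t_m}$. Now let $x\uparrow1$, $m\to\infty$ and $R\uparrow r(f_{\theta,b})$. ∎

**End of the proof.** Replace $f$ by $f^p$, of degree $d$. After an affine conjugacy, $f=f_{\theta,b}$ with $r(f)=1$. By (C), $\theta$ is Brjuno. Put
$$b_N=\min\big(1,r(f_{\theta_N,b})\big)\,b\in\mathcal K_{\theta_N}.$$
By Lemma 7, $b_N\to b$. The univalent maps $\phi_N$ converge to $\phi=\phi_f$ coefficientwise, hence locally uniformly on $\mathbb D$. Lemma 6 gives
$$|\phi(r\zeta)-\phi(r'\zeta)|\le\omega(r)\qquad(|\zeta|=1,\ r<r'<1).$$
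So $\phi$ extends continuously to $\overline{\mathbb D}$. By Koebe's distortion theorem, its modulus of continuity depends only on $d$ and $\theta$.

Suppose $\phi(\zeta)=\phi(u\zeta)$ with $|\zeta|=|u|=1$. Iterating $f$ gives the same equality along the orbit of $\zeta$ under the rotation, which is dense in the circle. So $\phi(z)=\phi(uz)$ on $\partial\mathbb D$, and hence on $\mathbb D$. This forces $u=1$. Thus $\partial\Delta=\phi(\partial\mathbb D)$ is a Jordan curve, which proves (a).

If $\theta$ is Herman, then (a) and (D) give a critical point on $\partial\Delta$. If $\theta$ is not Herman, Lemma 6 gives $|f'|\ge\delta(d,\theta)$ on $\Delta$, and hence on $\overline\Delta$. This proves (b) and completes the proof of (c). ∎
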